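\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,xspace}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\tO}{\tilde O}
\newcommand{\opt}{{\sf OPT}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\DS}{\textsc{Directed $k$-Spanner}\xspace}

\title{Approximating Directed Spanners Below $\sqrt n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A $k$-spanner of a directed graph is a subgraph in which no distance grows by more than a factor of $k$. The best known approximation ratio for finding the sparsest one has been $\tO(\sqrt n)$ since 2011 [Berman et al., ICALP '11], even for unweighted graphs and any fixed $k\ge5$. We give an $O(n^{0.499})$-approximation for unweighted directed graphs and every stretch $k\le n^{1/2500}$. The same ratio holds, with no restriction on the stretch, for transitive-closure spanners and for spanners of asymmetric metrics. For fixed $k$ we also give a simpler $\tO(n^{1/2-1/(4k-2)})$-approximation.

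We build on two ideas that Chlamt\'a\v{c}, Dinitz, Kortsarz and Laekhanukit [SODA '17] developed for pairwise spanners: replacing shortest-path trees by cheaper junction trees, and pruning a fractional solution at the median so that pieces of different paths can be joined without violating a distance bound.
\end{abstract}

\section{Introduction}

Every undirected graph has a sparse subgraph that preserves all distances up to a factor of three~\cite{ADDJS93}. Nothing of the kind is true for directed graphs: if all edges of a complete bipartite graph point the same way, none of them can be removed. The study of directed spanners has therefore centered on \emph{optimization}, in which we compete with the sparsest spanner of the given graph.

A sequence of papers~\cite{EP05,BGJRW09,BRR10,DK11} led to the $\tO(\sqrt n)$-approximation of Berman et al.~\cite{BBMRY13}. For unweighted graphs, better ratios were found for stretch at most four~\cite{KP94,BBMRY13,DZ16}. To our knowledge, no ratio of the form $n^{1/2-\Omega(1)}$ was known for any fixed stretch $k\ge5$, even for transitive-closure spanners. This left open whether $1/2$ is the right exponent, either for some fixed $k$ or in the limit as $k$ grows.

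In a separate line of work, Chlamt\'a\v{c}, Dinitz, Kortsarz and Laekhanukit~\cite{CDKL17} considered spanners that serve only specified pairs of vertices. There the optimum can be far smaller than $n$, which makes the shortest-path trees of~\cite{BBMRY13} too expensive. They used \emph{junction trees} instead, and showed how to make these respect hard distance bounds. In this paper we apply their ideas to the all-pairs problem, and show that the right exponent is bounded away from $1/2$.

\subsection{Our Results and Techniques}

Graphs are directed and simple, with positive edge lengths $\ell$. We write $d$ for distance in the input graph and $d_F$ for distance using only the edges of $F$. Our algorithms are randomized. They run in polynomial time and always return a valid spanner, and the ratios refer to its expected size.

\begin{definition}
In the \DS problem we are given a directed graph $G=(V,E)$ on $n$ vertices and a number $k\ge1$. The goal is to find a smallest set $H\subseteq E$ such that $d_H(u,v)\le k\cdot d(u,v)$ for all $u,v\in V$.
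\end{definition}

We begin with constant stretch.

\begin{theorem}\label{thm:constant}
For every fixed integer $k\ge2$, there is an $\tO(n^{1/2-1/(4k-2)})$-approximation algorithm for \DS in unweighted graphs.
\end{theorem}

For $k=5$ the ratio is $\tO(n^{4/9})$. The main tool extends the median pruning of~\cite{CDKL17}. Suppose that many short paths pass through one vertex. The first part of one path cannot always be joined to the second part of another, but it can if the first path reaches the vertex no later than the second. Median pruning uses this at the root of a junction tree. We use it at \emph{every} vertex, with fine quantiles in place of the median. The resulting mixture of paths is spread out enough that a sparse random sample contains one of them.

The gain in Theorem~\ref{thm:constant} disappears as $k$ grows. Our main result is that a fixed polynomial gain is possible.

\begin{theorem}\label{thm:main}
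There is an $O(n^{0.499})$-approximation algorithm for \DS in each of the following cases:
\begin{enumerate}
\item $G$ is unweighted and $k\le n^{1/2500}$;
\item $G$ is unweighted and transitively closed, and $k$ is arbitrary;
\item $G$ is complete, its lengths obey the triangle inequality, and $k$ is arbitrary.
\end{enumerate}
\end{theorem}

The second case is the \textsc{Transitive-Closure Spanner} problem of~\cite{BGJRW09}. All three cases follow from a bound in terms of one parameter.

\begin{definition}
The \emph{hop bound} of an instance is the least $L\ge1$ with the following property. Whenever $(s,t)\in E$ and $d(s,u)+d(u,z)+d(z,t)\le k\cdot\ell(s,t)$, some shortest path from $u$ to $z$ has at most $L$ edges.
\end{definition}

\begin{theorem}\label{thm:general}
There is an $\tO(L^{1/4}n^{1/2-1/900})$-approximation algorithm for \DS, with arbitrary lengths and stretch, where $L$ is the hop bound.
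\end{theorem}

In the first case of Theorem~\ref{thm:main} we have $L\le k$, and in the other two $L=1$. Since $1/900-1/10000>0.001$, Theorem~\ref{thm:general} implies Theorem~\ref{thm:main}. It gives no improvement when $L\ge n^{1/225}$. In particular, we do not beat $\sqrt n$ for all weighted graphs, or for unweighted graphs with large polynomial stretch.

The difficult instances are those where $\opt$ is about $n$ and each edge has about $\sqrt n$ vertices on its short detours. About $\sqrt n$ roots are needed to hit all these vertex sets, and we cannot afford a full shortest-path tree at each. As in~\cite{CDKL17}, a tree with few leaves and short paths would be cheaper. But in our problem every vertex is a terminal, so the terminals must first be connected to a small common set of leaves.

To do this we buy a set $F$ of edges such that no further edge would bring many new roots within reach. This choice forces structure on the unknown optimum. A typical optimal path, after it leaves the region served by $F$, stays for a while inside a tiny set of vertices, and we can list the candidates for that set. The same happens at the other end of the path. Every vertex between the two end pieces would be a usable root. If there are many usable roots then the junction trees suffice. If there are few then the middle of the path is easy to round.

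It remains to handle the end pieces. Their edges have nearly as many uses in the optimum as in our entire list of candidates. This lets us recover parts of the optimum, as \emph{clusters} of edges, by exploring outwards from a single edge. Apart from its middle, each path then needs only four edges and two clusters, and so the rounding for constant stretch applies.

\subsection{Related Work}

Elkin and Peleg~\cite{EP05} gave an $\tO(n^{2/3})$-approximation for stretch three. Bhattacharyya et al.~\cite{BGJRW09} obtained $\tO(n^{1-1/k})$, which was improved in~\cite{BRR10}, and Dinitz and Krauthgamer~\cite{DK11} obtained $\tO(n^{2/3})$ for all $k$. In unweighted graphs, $\tO(n^{1/3})$ is known for $k=3$~\cite{BBMRY13} and $k=4$~\cite{DZ16}, so Theorem~\ref{thm:constant} is of interest for $k\ge5$. For transitive-closure spanners, ratios below $\sqrt n$ were known when $k$ is polynomially large~\cite{BGJRW09,BRR10}. On the negative side, \DS is hard to approximate within $2^{\log^{1-\varepsilon}n}$ for fixed $k\ge3$ unless NP has quasi-polynomial algorithms~\cite{EP07}, and its flow LP has integrality gap $\Omega(n^{1/3-\varepsilon})$~\cite{DK11}.

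Junction trees originate in buy-at-bulk network design~\cite{CHKS10}. Their distance-constrained form has since been used for weighted pairwise spanners~\cite{GKL23} and in planar digraphs~\cite{CJ26}.

Several of our other ingredients also have earlier counterparts. Chlamt\'a\v{c} and Dinitz~\cite{CD14} exploited the small number of edges on a path when rounding an LP for low-degree spanners. We choose $F$ by Clarkson's reweighting method~\cite{Cla95}, analyzed by a backwards argument as in~\cite{GW01}. Our clusters are inspired by the neighborhood exploration used for Densest $k$-Subgraph and Minimum $k$-Union~\cite{BCCFV10,CDM17}. The union bound in Lemma~\ref{lem:glue} adapts the counting of antispanners in~\cite{BBMRY13}.

\section{An $n^{1/2-1/(4k-2)}$-approximation for constant stretch}\label{sec:constant}

In this section we prove Theorem~\ref{thm:constant}. The definitions and the rounding lemma allow arbitrary lengths, since we will need them again later.

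We may assume that $n$ is large and that no vertex is isolated, so $\opt\ge n/2$. We view each edge $p=(s,t)$ as a \emph{demand} with bound $D_p=k\cdot\ell(s,t)$, and say that $F$ \emph{settles} $p$ if $d_F(s,t)\le D_p$. A set is a $k$-spanner exactly when it settles every demand. Let
\[
V^p=\{v\mid d(s,v)+d(v,t)\le D_p\}.
\]
The demand is \emph{$h$-thick} if $|V^p|>h$, and \emph{$h$-thin} otherwise. The following claim is standard.

\begin{claim}[\cite{BGJRW09,DK11,BBMRY13}]\label{clm:thick}
For $1\le h\le n$, we can efficiently find $\tO(n^2/h)$ edges that settle all $h$-thick demands.
\end{claim}
\begin{proof}
Greedily choose $\tO(n/h)$ vertices that hit $V^p$ for every thick $p$. At each of them, take a shortest-path in-tree and out-tree.
\end{proof}

Fix an $h$-thin demand $p=(s,t)$ and a set $F_0$ of edges that we already own. An \emph{item} is a set of edges that we may buy. An \emph{$m$-step chain} consists of vertices $s=v_0,v_1,\dots,v_m=t$, items $C_1,\dots,C_m$, and for each $j$ a walk from $v_{j-1}$ to $v_j$ in $F_0\cup C_j$, such that the walks have total length at most $D_p$. Walks and items may be empty. Note that each $v_j$ lies in $V^p$.

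\begin{lemma}\label{lem:chain}
Let $\mu$ be a distribution on finitely many $m$-step chains, and let $\mu_j(C)$ be the probability that $C_j=C$. Let $N=2mh$, and suppose that $\alpha_1,\dots,\alpha_m>0$ satisfy
\[
\prod_{j=1}^m(1+N/\alpha_j)\le N.
\]
Independently for every $j$ and $C$, buy $C$ with some probability $q_j(C)\ge\min\{1,\alpha_j\mu_j(C)\}$. Then $F_0$ and the bought items settle $p$ with probability at least $1/4$.
\end{lemma}
\begin{proof}
For each $1\le j<m$ and each vertex $v$, sort the chains with $v_j=v$ by the length of their first $j$ steps. Cut this list into consecutive blocks, the first of $\mu$-mass at most $1/N$ and all others of mass exactly $1/N$. We split a chain into identical copies when necessary.

Now consider the following process. Draw $\pi_1$ from $\mu$. Given $\pi_j$, find its block in the list for $j$ and its vertex $v_j$. If this is the last block, abort. Otherwise draw $\pi_{j+1}$ from the next block, in proportion to $\mu$.

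Suppose that the process does not abort, and take step $j$ from $\pi_j$ for every $j$. By the sorting and induction, the first $j$ of these steps are together no longer than the first $j$ steps of $\pi_j$. Thus we obtain a chain.

Each block receives mass only from its predecessor, which is no heavier. By induction, therefore, $\Pr[\pi_j=\pi]\le\mu(\pi)$ for all $j$ and $\pi$. The probability of aborting at any given $j$ is then at most $h/N$, and the total probability of aborting is at most $1/2$. Also, conditioned on any history, $\Pr[\pi_{j+1}=\pi]\le N\mu(\pi)$.

Let $\nu(\bar C)$ be the probability that the process finishes with the item sequence $\bar C=(C_1,\dots,C_m)$, and let $|\nu|\ge1/2$ be the sum of these probabilities. For nonempty $A\subseteq[m]$, apply the unconditional bound to the first index of $A$ and the conditional bound to the others. This gives
\begin{equation}\label{eq:spread}
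\nu\{\bar C'\mid C'_j=C_j\text{ for all }j\in A\}\le N^{|A|-1}\prod_{j\in A}\mu_j(C_j).
\end{equation}

Let $\xi$ be the sum of $\nu(\bar C)/\prod_jq_j(C_j)$ over all $\bar C$ in the support of $\nu$ such that each $C_j$ was bought in trial $(j,C_j)$. Then $\E\xi=|\nu|$ and
\[
\E\xi^2=\sum_{\bar C,\bar C'}\nu(\bar C)\nu(\bar C')\prod_{j:\,C_j=C'_j}\frac1{q_j(C_j)}.
\]
For fixed $\bar C$, group the sequences $\bar C'$ by the set $A$ of indices with $C_j=C'_j$ and $q_j(C_j)<1$. For these indices $q_j(C_j)\ge\alpha_j\mu_j(C_j)$, so by~\eqref{eq:spread},
\[
\E\xi^2\le|\nu|\Big(1+\sum_{A\ne\emptyset}\frac{N^{|A|-1}}{\prod_{j\in A}\alpha_j}\Big)\le2|\nu|.
\]
Hence $\Pr[\xi>0]\ge(\E\xi)^2/\E\xi^2\ge1/4$. When $\xi>0$ we have bought all the items of some chain.
\end{proof}

Now let $G$ be unweighted and let $k$ be fixed. We use the flow relaxation of~\cite{DK11}, where $\mathcal P_p$ is the set of paths with at most $k$ edges that join the endpoints of $p$:
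\begin{align*}
\min\quad&\textstyle\sum_{e\in E}x_e\\
\text{s.t.}\quad&\textstyle\sum_{\pi\in\mathcal P_p}f_\pi=1&&\forall p\in E\\
&\textstyle\sum_{\pi\in\mathcal P_p:\,e\in\pi}f_\pi\le x_e&&\forall p,e\in E\\
&x,f\ge0
\end{align*}

\paragraph{Algorithm 1:}
\begin{itemize}
\item Set $h=n^{k/(2k-1)}$, $N=2kh$ and $\beta=N/(N^{1/k}-1)$.
\item Settle the $h$-thick demands by Claim~\ref{clm:thick}, and solve the LP.
\item In each of $\lceil 8k\ln n\rceil$ rounds, buy every edge $e$ independently with probability $\min\{1,\beta x_e\}$.
\item Buy the edge of every demand that is still unsettled.
\end{itemize}

\begin{lemma}
Algorithm 1 is an $\tO(n^{(k-1)/(2k-1)})$-approximation.
\end{lemma}
\begin{proof}
After padding with empty steps, the flow of a thin demand is a distribution on $k$-step chains whose nonempty items are single edges. Since $(1+N/\beta)^k=N$, Lemma~\ref{lem:chain} shows that any $k$ rounds settle the demand with probability at least $1/4$. So the last step buys $O(1)$ edges in expectation. The other steps buy $\tO(n^2/h+\beta\cdot\opt)$ edges. Finally, both $n/h$ and $\beta$ are $O(n^{(k-1)/(2k-1)})$, and $n\le2\opt$.
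\end{proof}

This proves Theorem~\ref{thm:constant}.

\section{Junction Trees and Clusters for \DS}\label{sec:structure}

We prove Theorem~\ref{thm:general} in this section and the next. Here we construct the junction trees, and show that a typical optimal path has a short description. In Section~\ref{sec:rounding} we round an LP over these descriptions.

\subsection{Useful lemmas from previous work}

The first lemma comes from running the algorithm of~\cite{BBMRY13} with thickness threshold $n/\sqrt{\opt}$, as noted in~\cite[Section 2]{CDKL17}.

\begin{lemma}[\cite{BBMRY13}]\label{lem:large}
\DS, with arbitrary lengths and stretch, has an $\tO(n/\sqrt{\opt})$-approximation algorithm.
\end{lemma}

\begin{lemma}[\cite{Has92,LR01}]\label{lem:rsp}
Suppose that the arcs of a directed graph have nonnegative lengths and prices, and that some $s$--$t$ path has length at most $D$. In polynomial time we can find such a path whose price is at most twice the least price of such a path.
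\end{lemma}

\subsection{Parameters}

The hop bound $L$ can be computed in polynomial time. Set
\[
\kappa=\frac{n^{1/450}}{\sqrt L},\qquad
\alpha=\sqrt{n/\kappa},\qquad
h=\sqrt{n\kappa},\qquad
g=\lceil\kappa L\rceil,\qquad
\rho=24\kappa g.
\]
Here $\alpha=L^{1/4}n^{1/2-1/900}$ is the ratio we want, and $h=\kappa\alpha=n/\alpha$. If $\kappa<1$ or $\opt>n\kappa$, then Lemma~\ref{lem:large} already gives ratio $\tO(\alpha)$. So assume that neither holds. Then
\[
1\le\kappa\le n^{1/450}\qquad\text{and}\qquad\rho\le48\kappa^2L=48n^{1/225}.
\]

By trying all values and keeping the smallest output, we may assume that we know $B=\max\{n,\opt\}$. Thus $B\le n\kappa=h^2$. Let $T=\lceil\alpha B\rceil$. Our goal is a spanner with $\tO(T)$ edges. For the analysis, fix an optimal spanner $O$.

Claim~\ref{clm:thick} settles the $h$-thick demands with $\tO(\alpha n)$ edges. From now on, let $P$ be a nonempty set of $h$-thin demands and let $K=|P|$. We will show how to settle $\Omega(K)$ of them in expectation.

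\subsection{Junction trees with few leaves}

Let $F\subseteq E$ and $p=(s,t)\in P$. For a vertex $z$, define
\begin{align*}
\phi^+_p(z)&=\text{the $g$-th smallest of the $n$ values }d_F(s,u)+d(u,z),\quad u\in V,\\
\phi^-_p(z)&=\text{the $g$-th smallest of the $n$ values }d(z,w)+d_F(w,t),\quad w\in V.
\end{align*}
These values may be infinite. By the triangle inequality,
\begin{equation}\label{eq:lip}
\phi^+_p(z')\le\phi^+_p(z)+d(z,z')\qquad\text{and}\qquad\phi^-_p(z)\le d(z,z')+\phi^-_p(z').
\end{equation}
The set of usable roots for $p$ is
\[
M_p=\{z\mid\phi^+_p(z)+\phi^-_p(z)\le D_p\}\subseteq V^p.
\]

\paragraph{Algorithm 2:} Let $c$ be a large constant.
\begin{itemize}
\item Make each vertex a \emph{root} with probability $\min\{1,c\ln n/\alpha\}$, and independently a \emph{leaf} with probability $\min\{1,c\ln n/g\}$.
\item For every root $z$ and leaf $u$, buy a shortest $u$--$z$ path with at most $L$ edges, if there is one. Do the same from $z$ to $u$.
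\end{itemize}

\begin{lemma}\label{lem:junction}
Algorithm 2 buys $\tO(T)$ edges in expectation. For any fixed $F$, with high probability these edges and $F$ settle every $p\in P$ with $|M_p|\ge\alpha$.
\end{lemma}
\begin{proof}
The expected number of edges is $\tO(\frac n\alpha\cdot\frac ng\cdot L)=\tO(\frac{n^2}{\alpha\kappa})=\tO(\alpha n)$.

With high probability, every $M_p$ of size at least $\alpha$ contains a root. Also, for every $p$ and $z$, the $g$ vertices that give the smallest values in the definition of $\phi^+_p(z)$ include a leaf, and likewise for $\phi^-_p(z)$. So each demand in question has a root $z$ and leaves $u,w$ with
\[
d_F(s,u)+d(u,z)+d(z,w)+d_F(w,t)\le D_p.
\]
By the definition of the hop bound, we bought shortest paths from $u$ to $z$ and from $z$ to $w$.
\end{proof}

We next choose $F$. For an edge $e=(a',a)$, let $\lambda_p(e)=d_F(s,a')+\ell(e)$. If $\lambda_p(e)<d_F(s,a)$, define
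\[
Z^+_p(e)=\{z\in V^p\mid\lambda_p(e)+d(a,z)<\phi^+_p(z)\},
\]
and otherwise let $Z^+_p(e)=\emptyset$. Informally, this is the set of potential roots that $s$ could reach more easily if we bought $e$. Define $Z^-_p(e)$ in the same way, with all edges reversed and the roles of $s$ and $t$ exchanged. The \emph{gain} of $e$ is
\[
\gamma_F(e)=\sum_{p\in P}\big(|Z^+_p(e)|+|Z^-_p(e)|\big)\le2Kh.
\]

\begin{claim}\label{clm:backward}
Let $e$ and the edges of $F$ be $T+1$ independent draws from any distribution on $E$. Then $\E\gamma_F(e)\le2Kh\cdot g/T$.
\end{claim}
\begin{proof}
Fix $p=(s,t)$ and $z\in V^p$. By symmetry it suffices to show that $\Pr[z\in Z^+_p(e)]\le g/T$.

Fix a sequence $e_0,\dots,e_T$ of edges. Let $U$ be the set of all its terms, and let $F_i$ be the set of terms that remain when position $i$ is omitted. Call $i$ \emph{special} if $z\in Z^+_p(e_i)$ when $F=F_i$. We show that at most $g$ indices are special. The claim follows, since the draws are exchangeable.

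Let $a_i$ be the head of $e_i$. If $i$ is special, then adding $e_i$ to $F_i$ shortens the distance to $a_i$. So $e_i\notin F_i$, every shortest $s$--$a_i$ path in $U$ ends with $e_i$, and $\lambda_p(e_i)=d_U(s,a_i)$. In particular, distinct special indices have distinct heads.

Write $b_i=d_U(s,a_i)+d(a_i,z)$. Choose a special $i$ for which $(b_i,d_U(s,a_i))$ is lexicographically largest, and let $j$ be another special index. If a shortest $s$--$a_j$ path in $U$ passed through $a_i$, we would have $b_j\ge b_i$ and $d_U(s,a_j)>d_U(s,a_i)$, contrary to this choice. Therefore $d_{F_i}(s,a_j)+d(a_j,z)=b_j\le b_i$. If there were $g$ such indices $j$, then $\phi^+_p(z)\le b_i$ for $F=F_i$, and $i$ would not be special.
\end{proof}

\begin{lemma}\label{lem:gain}
We can efficiently sample a set $F$ of at most $T$ edges such that $\E\gamma_F(e)\le6Khg/T$ for every $e\in E$.
\end{lemma}
\begin{proof}
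Give every edge weight $w_e=1$, and run $R=\lceil T\ln|E|\rceil$ rounds. In round $r$, form $F_r$ from $T$ independent draws proportional to the weights. Then multiply each $w_e$ by $1+\gamma_{F_r}(e)/(2Kh)$. Output $F_r$ for a uniformly random $r$.

By Claim~\ref{clm:backward}, each round multiplies the expected total weight by at most $1+g/T$. By Jensen's inequality, each final weight satisfies
\[
\E\ln w_e\le\ln|E|+Rg/T\le2Rg/T.
\]
On the other hand, $\ln(1+y)\ge y\ln2$ on $[0,1]$, so $\ln w_e\ge\frac{\ln2}{2Kh}\sum_r\gamma_{F_r}(e)$. The lemma follows because $4/\ln2<6$.
\end{proof}

\subsection{Clusters}

Fix the set $F$ from Lemma~\ref{lem:gain}. For $p\in P$ and $a\in V^p$, the sets $Z^+_p(e)$ over all edges $e$ entering $a$ are nested, since they shrink as $\lambda_p(e)$ grows. Take the largest of them that has at most $\rho$ vertices, or the empty set if there is none. Let $S^+_{p,a}$ be the set of edges of $G$ inside it. Define $S^-_{p,a}$ symmetrically, using the edges leaving $a$.

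This gives an indexed family $(S_i)$ of at most $2Kh$ \emph{candidate sets}, each with at most $\rho^2$ edges. Call an edge \emph{popular} if it lies in more than
\[
\Delta=2Kh\rho^2/T
\]
candidate sets. There are at most $T$ popular edges. Let $F^*$ consist of $F$ and the popular edges, and delete the popular edges from all candidate sets.

Let $J=\lfloor\log_2(2n^2)\rfloor+1$. For $Y\subseteq E$ and $\theta\in\{1,2,4,\dots,2^{J-1}\}$, define
\[
N_\theta(Y)=\{e\mid e\text{ lies in at least $\theta$ of the candidate sets that meet }Y\}.
\]
At most $|Y|\Delta$ candidate sets meet $Y$, so
\begin{equation}\label{eq:nbr}
|N_\theta(Y)|\le|Y|\Delta\rho^2/\theta.
\end{equation}
A \emph{cluster} is a set obtained from a single edge by between one and eight operations $N_\theta$, with any choices of $\theta$. There are at most $8|E|J^8$ clusters, and we can list them all. Set
\[
\Gamma=16\kappa\rho^5J\qquad\text{and}\qquad\Lambda=8\rho J\,\Gamma^{9/2}B^{1/8}.
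\]

\begin{lemma}\label{lem:cluster}
Suppose that for at most $2K$ indices $i$ we are given a nonempty set $Q_i\subseteq S_i\cap O$ with $|Q_i|\le\rho$. Then there is a family of clusters of total size at most $\Lambda B$ such that all but $K/4$ of the sets $Q_i$ are contained in a member of the family.
\end{lemma}
\begin{proof}
Let $\tau=K/(4B)$. We show that whenever more than $K/4$ of the sets remain, some cluster $C$ contains a positive number $m$ of them and satisfies
\begin{equation}\label{eq:density}
|C|/m\le\Gamma^{9/2}B^{1/8}\rho J/\tau.
\end{equation}
Choosing such clusters repeatedly gives total size at most $2K$ times the right-hand side, which is $\Lambda B$.

While some edge lies in at least one and at most $\tau$ of the remaining sets, put those sets aside. This happens for at most $B$ edges, so at most $K/4$ sets are put aside. We are left with a nonempty collection in which every edge that occurs lies in more than $\tau$ sets. We work only with this collection.

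Choose an edge $e_0$ that occurs, and let $X_0=Y_0=\{e_0\}$. We construct sets $X_r\subseteq Y_r$ for $r=1,\dots,8$, where $Y_r$ is a cluster and $X_r$ is a nonempty set of edges that occur.

Given $X_r$ and $Y_r$, let $I$ be the set of indices $i$ for which $Q_i$ meets $X_r$. Then $|I|\ge\tau|X_r|/\rho$. Let $\deg(e)$ be the number of $i\in I$ with $e\in Q_i$, and for each $i\in I$ choose an edge $e_i\in Q_i$ of minimum degree. These degrees lie between $1$ and $2n^2$. So for some power of two $\theta$, the set $I_r=\{i\in I\mid\theta\le\deg(e_i)<2\theta\}$ satisfies
\begin{equation}\label{eq:bucket}
|I_r|\ge\tau|X_r|/(\rho J).
\end{equation}
Put $X_{r+1}=\{e_i\mid i\in I_r\}$ and $Y_{r+1}=N_\theta(Y_r)$. For every $i\in I$, the set $S_i$ meets $Y_r$. Hence $Y_{r+1}$ contains every edge of degree at least $\theta$, and so it contains all of $Q_i$ for every $i\in I_r$. In particular $X_{r+1}\subseteq Y_{r+1}$.

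We have $|X_{r+1}|\ge|I_r|/(2\theta)$ and $\Delta/\tau\le8\kappa\rho^2$. Together with~\eqref{eq:nbr} and~\eqref{eq:bucket}, this gives
\[
\frac{|Y_{r+1}|}{|X_{r+1}|}\le\frac{2\Delta\rho^3J}{\tau}\cdot\frac{|Y_r|}{|X_r|}\le\Gamma\cdot\frac{|Y_r|}{|X_r|}.
\]
Thus $|Y_{r+1}|\le\Gamma^{r+1}|X_{r+1}|$. Using~\eqref{eq:bucket} again,
\[
\prod_{r=0}^7\frac{|Y_{r+1}|}{|I_r|}
\le\prod_{r=0}^7\Big(\Gamma^{r+1}\cdot\frac{\rho J}{\tau}\cdot\frac{|X_{r+1}|}{|X_r|}\Big)
=\Gamma^{36}\Big(\frac{\rho J}{\tau}\Big)^8|X_8|.
\]
Since $X_8\subseteq O$, we have $|X_8|\le B$. So one of the eight clusters satisfies~\eqref{eq:density}.
\end{proof}

\subsection{The structure of optimal paths}

Our items are now the single edges, the clusters, and the empty set. We regard these three kinds of item as distinct.

For $p=(s,t)$, build a layered graph on seven copies $V_0,\dots,V_6$ of $V$, with two kinds of arcs.
\begin{itemize}
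\item For $j\in[6]$, an item $C$, and vertices $u,v$ with $d_{F^*\cup C}(u,v)<\infty$, there is an arc of \emph{type $j$} from $u\in V_{j-1}$ to $v\in V_j$. It has label $C$ and length $d_{F^*\cup C}(u,v)$. The nonempty labels allowed are clusters for $j\in\{2,5\}$, and single edges for the other $j$.
\item For each edge $e$ of $G[M_p]$, there is a corresponding arc of \emph{type $0$} inside $V_3$. It has label $e$ and length $\ell(e)$.
\end{itemize}
A \emph{route} for $p$ is a simple path of length at most $D_p$ from $s\in V_0$ to $t\in V_6$. It has a \emph{head} of three arcs, a possibly empty \emph{middle} inside $V_3$, and a \emph{tail} of three arcs.

\begin{lemma}\label{lem:structure}
With probability at least $1/3$ over $F$, there is a family $\mathcal C^*$ of clusters, of total size at most $\Lambda B$, such that at least $K/4$ demands have a route whose nonempty labels are all edges of $O$ or members of $\mathcal C^*$.
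\end{lemma}
\begin{proof}
A demand settled by $F$ has a route with empty labels. For any other demand $p=(s,t)$, fix a simple path $s=v_0,\dots,v_m=t$ in $O$ of length at most $D_p$. Let $\sigma_q$ be the length of the path up to $v_q$.

Let $i$ be the first index with $d_F(s,v_i)>\sigma_i$, and let $e^+_p=(v_{i-1},v_i)$. Then $\lambda_p(e^+_p)\le\sigma_i<d_F(s,v_i)$. Let $j\ge i$ be the first index with $v_j\notin Z^+_p(e^+_p)$, or $j=m+1$ if there is none. If $j\le m$, then
\[
\phi^+_p(v_j)\le\lambda_p(e^+_p)+d(v_i,v_j)\le\sigma_j.
\]
By~\eqref{eq:lip}, we get $\phi^+_p(v_q)\le\sigma_q$ for all $j\le q\le m$. Let $Q^+_p$ be the set of edges of the subpath $v_i,\dots,v_{j-1}$ that are not popular.

Working from the other end, define $e^-_p$, an index $j'\in\{-1,\dots,m-1\}$, and $Q^-_p$ symmetrically. Then $\phi^-_p(v_q)\le\sigma_m-\sigma_q$ for all $0\le q\le j'$.

By Lemma~\ref{lem:gain},
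\[
\E\sum_p\big(|Z^+_p(e^+_p)|+|Z^-_p(e^-_p)|\big)\le\sum_{e\in O}\E\gamma_F(e)\le6K\kappa g=K\rho/4.
\]
Discard each demand whose term in the first sum exceeds $\rho$. In expectation we discard at most $K/4$ demands. For the others, $Q^+_p$ has at most $\rho$ edges and lies in the candidate set $S^+_{p,v_i}$, and similarly for $Q^-_p$. Apply Lemma~\ref{lem:cluster} to those of these sets that are nonempty. This gives $\mathcal C^*$. Discard the at most $K/4$ demands that have an uncovered set. At least $K/2$ demands survive in expectation, so at least $K/4$ survive with probability at least $1/3$.

It remains to give a route for a surviving demand. For every $q\le\min\{j,m\}$ there is a head of length at most $\sigma_q$ that ends at $v_q$. Indeed, if $q<i$ then $F$ suffices. Otherwise we follow $F$ to $v_{i-1}$ and then follow the path. The only labels needed, in order, are $e^+_p$, a cluster of $\mathcal C^*$ containing $Q^+_p$, and the edge $(v_{j-1},v_j)$; any that is not needed is replaced by the empty label. Symmetrically, for every $q\ge\max\{j',0\}$ there is a tail of length at most $\sigma_m-\sigma_q$ that starts at $v_q$.

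If $j\le j'$, then the vertices $v_j,\dots,v_{j'}$ all lie in $M_p$, and we use them as the middle. If $j>j'$, we join a head and a tail at $q=\min\{j,m\}$, with an empty middle.
\end{proof}

\section{An $n^{0.499}$-approximation for \DS}\label{sec:rounding}

\subsection{The LP relaxation}

Algorithm 2 takes care of the demands with many usable roots. Let $P'=\{p\in P\mid|M_p|<\alpha\}$, and let $\mathcal R_p$ be the set of routes for $p$. The following LP has a variable $x_C$ for every nonempty item $C$, written $x_e$ for a single edge, and a variable $f_\pi$ for every route. Let $\mathcal R_p(j,C)$ be the set of routes for $p$ that use an arc of type $j$ with label $C$.
\begin{align*}
\max\quad&\textstyle\sum_{p\in P'}\sum_{\pi\in\mathcal R_p}f_\pi\\
\text{s.t.}\quad&\textstyle\sum_{\pi\in\mathcal R_p}f_\pi\le1&&\forall p\in P'\\
&\textstyle\sum_{\pi\in\mathcal R_p(j,C)}f_\pi\le x_C&&\forall p\in P',\ j\in\{0,\dots,6\},\ C\ne\emptyset\\
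&\textstyle\sum_{e\in E}x_e\le B\\
&\textstyle\sum_{\text{clusters }C}|C|\,x_C\le\Lambda B\\
&x,f\ge0
\end{align*}

As in~\cite{DK11}, we solve it approximately through its dual, which has polynomially many variables. The dual constraint for a route $\pi\in\mathcal R_p$ has the form $u_p+\mathrm{price}_p(\pi)\ge1$. Here the price is a sum of nonnegative prices on the arcs of the layered graph, because a route uses each combination of type and label at most once. By Lemma~\ref{lem:rsp}, we can either find a violated route constraint or certify that all of them hold after the dual solution is doubled. The ellipsoid method then gives a primal solution with polynomial support and at least half the optimal value.

\subsection{The rounding}

\paragraph{Algorithm 3:} Let $c'$ be a large constant.
\begin{itemize}
\item Form a set $F'$ by taking each edge $e$ independently with probability $\min\{1,c'\alpha x_e\ln n\}$. Buy $F'$.
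\item For each $j\in\{1,3,4,6\}$, buy each edge $e$ independently with probability $\min\{1,64\alpha x_e\}$.
\item For each $j\in\{2,5\}$, buy each cluster $C$ independently with probability $\min\{1,64\alpha x_C/\Lambda\}$.
\end{itemize}

By the two budget constraints, this buys $\tO(T)$ edges in expectation. We first show that $F'$ can replace the middles of the routes while preserving the flow on their heads and tails.

\begin{lemma}\label{lem:glue}
Let $p\in P'$ have total flow at least $1/32$. With high probability over $F'$, there is a distribution $\mu$ on $6$-step chains for $p$, with $F_0=F^*\cup F'$, such that the nonempty items in step $j$ are of the kind allowed for type $j$ and satisfy $\mu_j(C)\le64x_C$.
\end{lemma}
\begin{proof}
We consider only routes for $p$ with positive flow. For such a route $\pi$, let $y(\pi)$ be the vertex where its head ends and $y'(\pi)$ the vertex where its tail starts. Let $a(\pi)$ be the length of its head, and let $b(\pi)$ be the length of its head and middle together. Say that $\pi$ \emph{joins} $\pi'$ if
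\[
a(\pi)+d_{F'}(y(\pi),y'(\pi'))\le b(\pi').
\]
In this case the head of $\pi$, a shortest path in $F'$, and the tail of $\pi'$ form a $6$-step chain, where we count the path in $F'$ as part of the third step.

Call $\psi:M_p\to[0,\infty]$ a \emph{labeling} if it arises from a forest of out-trees spanning $G[M_p]$ as follows. Each tree root has value $\infty$ or $a(\pi)$ for some route $\pi$, and the value increases by $\ell(e)$ along each forest edge $e$. Each vertex has polynomially many choices of parent or root value, so there are $n^{O(\alpha)}$ labelings. An edge $(u,v)$ of $G[M_p]$ \emph{violates} $\psi$ if $\psi(v)>\psi(u)+\ell(u,v)$.

If the edges violating a given labeling have total $x$-value more than $1/64$, then $F'$ misses all of them with probability at most $n^{-c'\alpha/64}$. By a union bound, with high probability this happens for no labeling. Assume that this is so.

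Let $A$ be any set of routes, and let $A'$ be the set of routes that are joined by some member of $A$. With $F''=F'\cap E(G[M_p])$, define
\[
\psi(v)=\min\{a(\pi)+d_{F''}(y(\pi),v)\mid\pi\in A,\ y(\pi)\in M_p\}.
\]
A shortest-path forest shows that $\psi$ is a labeling, and no edge of $F'$ violates it. Therefore the routes whose middle contains a violating edge carry at most $1/64$ flow.

Every other route $\pi\in A$ belongs to $A'$. If its middle is empty, then it joins itself. Otherwise we follow its middle to get $\psi(y'(\pi))\le b(\pi)$, which says that some member of $A$ joins it. We conclude that
\[
f(A')\ge f(A)-1/64\qquad\text{for every }A.
\]

By the max-flow min-cut theorem, we can put nonnegative weights on the pairs $(\pi,\pi')$ in which $\pi$ joins $\pi'$, so that both marginals are at most $f$ and the total weight is at least $1/32-1/64=1/64$. Normalize these weights, and map each pair to its chain. The capacity constraints give $\mu_j(C)\le64x_C$.
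\end{proof}

\begin{lemma}\label{lem:round}
If $p\in P'$ has total flow at least $1/32$, then $F^*$ and the edges bought by Algorithm 3 settle $p$ with probability at least $1/5$.
\end{lemma}
\begin{proof}
Fix $F'$ as in Lemma~\ref{lem:glue}, and regard the empty item as always bought. We apply Lemma~\ref{lem:chain} with $m=6$ and $N=12h$, taking $\alpha_2=\alpha_5=\alpha/\Lambda$ and $\alpha_j=\alpha$ for the other $j$. Since $h=\kappa\alpha$,
\[
\prod_{j=1}^6(1+N/\alpha_j)=(1+12\kappa)^4(1+12\kappa\Lambda)^2=O(\kappa^6\Lambda^2)=\tO(\kappa^{15}\rho^{47}B^{1/4}).
\]
Now $\kappa^{15}\rho^{47}=O(n^{109/450})$ and $B^{1/4}\le\sqrt h$. Because $109/450<1/4$ and $n^{1/4}\le\sqrt h$, the product is $o(h)$. So it is at most $N$ for large $n$, and $p$ is settled with conditional probability at least $1/4$.
\end{proof}

\subsection{Putting it Together}

\paragraph{Algorithm 4:}
\begin{itemize}
\item Settle the $h$-thick demands by Claim~\ref{clm:thick}.
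\item Repeat the following $O(\log n)$ times, with $P$ the set of unsettled demands, stopping if $P$ is empty.
\begin{itemize}
\item Sample $F$ by Lemma~\ref{lem:gain}. Compute the clusters and buy $F^*$.
\item Run Algorithm 2.
\item Solve the LP to within a factor of two, and run Algorithm 3.
\end{itemize}
\item Buy the edge of every demand that is still unsettled.
\end{itemize}

\begin{lemma}
Algorithm 4 returns a $k$-spanner of expected size $\tO(\alpha B)$.
\end{lemma}
\begin{proof}
The last step ensures that the output is a $k$-spanner. The first step and each iteration buy $\tO(T)$ edges in expectation. So it suffices to show that each iteration settles a constant fraction of $P$ in expectation, for then the last step buys $O(1)$ edges in expectation.

Suppose that the event in Lemma~\ref{lem:structure} occurs, which has probability at least $1/3$. If at least $K/8$ demands have $|M_p|\ge\alpha$, then with high probability they are settled, by Lemma~\ref{lem:junction}.

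Otherwise at least $K/8$ of the demands given by Lemma~\ref{lem:structure} lie in $P'$. Put one unit of flow on each of their routes, and set $x$ to $1$ on the edges of $O$ and the clusters of $\mathcal C^*$. This is a feasible LP solution of value at least $K/8$. Our solution therefore has value at least $K/16$, and so at least $K/32$ demands have flow at least $1/32$. By Lemma~\ref{lem:round}, each of them is settled with probability at least $1/5$.
\end{proof}

Since $B\le2\opt$, this proves Theorem~\ref{thm:general}, and with it Theorem~\ref{thm:main}.

\end{document}
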